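\documentclass[11pt,reqno,a4paper]{amsart}

\usepackage[plain]{fullpage}
\usepackage[T1]{fontenc}
\usepackage{amssymb,mathtools}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\FF}{\mathbf{F}}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\li}{li}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\ge}{\geqslant}
\renewcommand{\le}{\leqslant}

\begin{document}

\title{Irreducibility of Fekete polynomials for infinitely many primes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f_p$ be the Fekete polynomial $\sum_{a=1}^{p-1}\bigl(\frac ap\bigr)X^a$ with its roots at $0$ and $\pm1$ removed. It is conjectured that $f_p$ is irreducible for every prime $p\ge7$. We show, without any hypothesis, that it is irreducible for infinitely many $p$. Under GRH, these primes have density one.
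\end{abstract}

\maketitle

\section{Introduction}

Let $p\ge7$ be a prime, let $\chi$ be the Legendre symbol modulo $p$, and let $F_p(X)=\sum_{a=1}^{p-1}\chi(a)X^a$ be the Fekete polynomial. Put
\[
f_p(X)\coloneqq
\begin{cases}
F_p(X)/\bigl(X(1-X)\bigr) & \text{if } p\equiv3\pmod4,\\
F_p(X)/\bigl(X(1-X)^2(1+X)\bigr) & \text{if } p\equiv1\pmod4.
\end{cases}
\]
This is a monic reciprocal polynomial in $\Z[X]$ that does not vanish at $0$ or $\pm1$; see \cite[Lemma~4]{CGPS} and \cite[\S\S2--3]{MNT}. Lemmermeyer observed (see \cite{OEIS}) that, apparently,
\begin{equation}\label{eq:con}
f_p\text{ is irreducible over $\Q$ for every }p\ge7,
\end{equation}
and this is part of the conjectures of Min\'a\v{c}, Nguyen and T\^an \cite{MNT} on the Galois group of $f_p$.

For polynomials with independent random coefficients, irreducibility with high probability has been proved under the Generalized Riemann Hypothesis (GRH) \cite{BV}, and unconditionally for signs in special degrees \cite{BHKP} and for coefficients in $\{0,1\}$ \cite{Kogler}. Random multiplicative signs were treated by Varj\'u and Xu \cite{VX} under GRH, and by Klurman and Matei \cite{KM} unconditionally when the number of terms is a power of $2$. The last two papers deduce that $\sum_{a\le N}\chi(a)X^{a-1}$ is irreducible for most $p$, in ranges where $N$ is at most a power of $\log p$. For the full polynomial, as far as we know, \eqref{eq:con} has been established only for finitely many primes, by computation. We prove it for infinitely many:

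\begin{theorem}\label{thm:short}
The number of primes $p\le x$ for which $f_p$ is irreducible is $\gg x/(\log x)^{16}$ as $x\to\infty$. Moreover, every reduced residue class contains infinitely many such primes.
\end{theorem}

Modulo $2$, the polynomial $f_p$ divides $X^{p-1}-1$. When $q=(p-1)/2$ is a prime with primitive root~$2$, this shows that $f_p$ has at most two irreducible factors; but it is not even known that $(p-1)/2$ is prime infinitely often. The following criterion asks much less of $p-1$, and Theorem~\ref{thm:short} is a consequence of it.

\begin{theorem}\label{thm:main}
Let $p$ be a prime exceeding a suitable absolute constant, and write $p-1=2^km$ with $m$ odd. Suppose that $m$ has a divisor $u$ such that $2^ku\ge(\log p)^{15}$ and
\begin{equation}\label{eq:crit}
[\FF_2(\xi):\FF_2(\xi^u)]\ge u/4
\end{equation}
for all but at most $m/(\log p)^{15}$ of the $m$th roots of unity $\xi\in\overline{\FF}_2$. Then $f_p$ is irreducible. In particular, taking $u=1$, the polynomial $f_p$ is irreducible whenever $2^k\ge(\log p)^{15}$.
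\end{theorem}

Standard conjectures give more. Below, $M(B)=\prod_{B(\beta)=0}\max(1,|\beta|)$ is the Mahler measure of a monic polynomial $B$, and GRH refers to Dedekind zeta functions.

\begin{theorem}\label{thm:cond}\hfill
\begin{itemize}
\item[(i)] Under GRH, $f_p$ is irreducible for all but $o(\pi(x))$ primes $p\le x$.
\item[(ii)] If no monic $B\in\Z[X]$ has $1<M(B)<1.08$, then $f_p$ is irreducible for all large $p$. This hypothesis follows from Lehmer's conjecture in the form that $1.176\ldots$ is the least measure exceeding~$1$.
\end{itemize}
\end{theorem}

\begin{remark}
We do not prove \eqref{eq:con} for all primes, and we make no claim about the Galois group.
\end{remark}

\begin{remark}
In the proofs we may take $p$ to be large, and we write $F=F_p$ and $f=f_p$. Implied constants are absolute, except in \S\ref{sec:short}. We set $e(x)\coloneqq e^{2\pi ix}$ and $\zeta\coloneqq e(1/p)$, and $\Phi_n$ is the $n$th cyclotomic polynomial.
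\end{remark}

\section{A large factor and moments modulo \texorpdfstring{$p^2$}{p\^{}2}}\label{sec:padic}

In this section we split off an irreducible factor of $f$ that accounts for nearly all of the Gauss sum $F(\zeta)$. We use the Newton polygon argument of \cite[\S2]{BHKP}, at the prime $p$ instead of $2$. It needs a coefficient of $F(X+1)$ of small index and valuation $1$. To find one, we combine Voronoi's congruence with an auxiliary construction in the style of Stepanov \cite{Stepanov}.

\begin{lemma}\label{lem:moment}
For some $0\le j\le4p^{2/3}$, the integer $\sigma_j\coloneqq\sum_{a=1}^{p-1}\chi(a)a^j$ is not divisible by $p^2$.
\end{lemma}

\begin{proof}
Let $N\coloneqq\lceil p^{1/3}\rceil$, so that $3N^2\le4p^{2/3}$, and suppose that $p^2\mid\sigma_j$ for $0\le j\le3N^2$. For $1\le c\le2N$, define $s_c\colon\FF_p\to\FF_p$ by $s_c(a)=\chi(a)\lfloor ca/p\rfloor$ for $0\le a<p$. Since $a\mapsto ca-p\lfloor ca/p\rfloor$ permutes $\{1,\dots,p-1\}$, for $j\ge1$ we have
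\[
\chi(c)\sigma_j=\sum_{a=1}^{p-1}\chi(a)\bigl(ca-p\lfloor ca/p\rfloor\bigr)^j
\equiv c^j\sigma_j-jpc^{j-1}\sum_{a=1}^{p-1}\chi(a)\lfloor ca/p\rfloor a^{j-1}\pmod{p^2}.
\]
Hence $s_c$ is orthogonal to every $P\in\FF_p[X]$ of degree $<3N^2$, meaning that $\sum_{a\in\FF_p}s_c(a)P(a)=0$.

As $(N+1)N^2>p$, there are $P_0,\dots,P_N\in\FF_p[X]$ of degree $<N^2$, not all zero, such that the operator
\[
(Ts)(a)\coloneqq\sum_{i=0}^NP_i(a)s(a+i)
\]
on functions $s\colon\FF_p\to\FF_p$ satisfies $T\chi=0$. Let $K$ be the largest index with $P_K\ne0$.

We claim that $Ts_c=0$. By the first paragraph, $Ts_c$ is orthogonal to all polynomials of degree $\le2N^2$. Let $0\le a<p$. If $a+K<p$ and $\lfloor cx/p\rfloor$ is constant on the integers $x\in[a,a+K]$, then $(Ts_c)(a)$ is a multiple of $(T\chi)(a)=0$. Otherwise $a<\lceil gp/c\rceil\le a+K$ for some $1\le g\le c$. So $Ts_c$ is supported on at most $cK\le2N^2$ points, and the claim follows from the nonvanishing of Vandermonde determinants.

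Now let $1\le g<c\le2N$ and $b\coloneqq\lceil gp/c\rceil$. Since $p/c>N\ge K$, we have $K<b<p$, and $\lfloor cx/p\rfloor$ equals $g-1$ for $b-K\le x<b$ and equals $g$ for $x=b$. Therefore
\[
0=(Ts_c)(b-K)=(g-1)(T\chi)(b-K)+P_K(b-K)\chi(b),
\]
so $P_K(b-K)=0$. Distinct fractions $g/c$ differ by at least $1/(4N^2)>1/p$, so they give distinct values of $b$. There are $(12/\pi^2+o(1))N^2$ such fractions, which contradicts $\deg P_K<N^2$.
\end{proof}

\begin{lemma}\label{lem:A}
We have $f=AQ$ with $A,Q\in\Z[X]$ monic, where $A$ is irreducible of degree at least $(p-1)/2-4p^{2/3}$, and every monic divisor $B\in\Z[X]$ of $Q$ satisfies
\[
0\le\log\lvert\Res(B,\Phi_p)\rvert\le4p^{2/3}\log p.
\]
\end{lemma}

\begin{proof}
Let $n\coloneqq(p-1)/2$ and write $F(X+1)=\sum_ic_iX^i$, so that $c_i=\sum_a\chi(a)\binom ai$. Euler's criterion $\chi(a)\equiv a^n\pmod p$ gives $p\mid c_i$ for $i<n$ and $p\nmid c_n$. Let $j$ be the least index with $p^2\nmid c_j$. Every power $a^l$ is an integral combination of the $\binom ai$ with $i\le l$, so $j\le4p^{2/3}<n/2$ by Lemma~\ref{lem:moment}. The segment from $(j,1)$ to $(n,0)$ is therefore an edge of the $p$-adic Newton polygon of $F(X+1)$. It has no interior lattice point, so it corresponds to a factor of degree $n-j$ that is irreducible over $\Q_p$ and whose roots have positive valuation. Thus $F$ has a monic irreducible factor $A\in\Z[X]$ that is divisible modulo $p$ by $(X-1)^{n-j}$. As $\deg A>1$, it divides $f$. Put $Q\coloneqq f/A$.

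The multiplicity of $1$ as a root of $F\bmod p$ is $n$, so its multiplicity $\nu$ as a root of $B\bmod p$ is at most $j$. Since $\nu<p-1$, the $(1-\zeta)$-adic valuation of $B(\zeta)$ is $\nu$. Also $B(\zeta)$ divides $F(\zeta)$ in $\Z[\zeta]$, and $F(\zeta)^2=\pm p$. Hence the norm of $B(\zeta)$ is $\pm p^\nu$.
\end{proof}

The rational function $G(X)\coloneqq F(X)/(1-X^p)=\sum_{a\ge1}\chi(a)X^a$ has poles only at the primitive $p$th roots of unity. For every prime $q$, comparing power series gives
\begin{equation}\label{eq:dist}
\sum_{\eta^q=1}G(\eta X)=q\chi(q)G(X^q).
\end{equation}
We use this identity first to exclude cyclotomic factors. As in the case of principal characters \cite{HNTT}, the question comes down to the nonvanishing of $L$-values.

\begin{lemma}\label{lem:cyc}
No root of $f$ is a root of unity.
\end{lemma}

\begin{proof}
Suppose that $\Phi_n\mid f$. Then $n\ge3$, and $p\nmid n$ because $\deg f<p-1$. Assume that $G$ vanishes at all roots of unity of exact order $n'$, where $n'\mid n$, and let $q$ be a prime factor of $n'$. We claim that the same holds for $n'/q$. If $q^2\mid n'$, evaluate \eqref{eq:dist} at a root of unity of order $n'$: every term on the left vanishes. If $q^2\nmid n'$, choose $\xi$ of order $n'/q$ with $|G(\xi^q)|$ maximal. Then \eqref{eq:dist} reads $G(\xi)=\pm qG(\xi^q)$, so the maximum is $0$. This proves the claim, and so $G$ vanishes at every $n$th root of unity.

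Choose a primitive character $\psi$, possibly trivial, of conductor dividing $n$ such that $\chi\psi$ is odd; this is possible as $n\ge3$. The function $\sum_{a\ge1}\chi\psi(a)X^a$ is a linear combination of the $G(\xi X)$ with $\xi^n=1$, so it vanishes at $X=1$. But its value there is $L(0,\chi\psi)$, which is nonzero because $\chi\psi$ is odd and primitive.
\end{proof}

\section{The Mahler measure of a second factor}\label{sec:arch}

Suppose that $f$ is reducible, so that $Q\ne1$ in Lemma~\ref{lem:A}. In this section and the next, $B$ is a monic irreducible divisor of $Q$ of least degree, and
\[
d\coloneqq\deg B\le p/2+4p^{2/3},\qquad \mu\coloneqq\log M(B),\qquad H\coloneqq p\mu/d.
\]
Our aim here is an upper bound for $\mu e^H$. In \S\ref{sec:main} we will contradict it by a $2$-adic argument.

We need the theorem of Amoroso and Zannier \cite[Theorem~1.1]{AZ}: if $L/\Q$ is abelian, $\beta\ne0$ is algebraic and not a root of unity, and $D=[L(\beta):L]$, then the absolute logarithmic Weil height of $\beta$ is $\gg D^{-1}(\log\log5D/\log2D)^{13}$. A root $\beta$ of $B$ has height $\mu/d$, so by Lemma~\ref{lem:cyc},
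\begin{equation}\label{eq:AZ}
\mu\gg\frac{d}{[L(\beta):L]}\,(\log p)^{-13}\ge(\log p)^{-13}\qquad\text{for every abelian }L/\Q.
\end{equation}

The next proof uses the interpolation of $F$ at the $p$th roots of unity, which Conrey, Granville, Poonen and Soundararajan \cite{CGPS} employed to count zeros on the unit circle.

\begin{lemma}\label{lem:arch}
Uniformly for $\lambda\ge1/16$,
\[
p\mu\le\lambda d+\frac{pe^{-2\lambda}}{18e}+O(p^{2/3}\log p).
\]
\end{lemma}

\begin{proof}
For a root $\beta$ of $B$, put $z=\beta$ if $|\beta|\le1$ and $z=1/\beta$ otherwise, and let $w_\beta\coloneqq z^p$. Then
\[
M(B)^p\prod_\beta|1-w_\beta|=\prod_\beta|\beta^p-1|=|B(1)\Res(B,\Phi_p)|.
\]
The coefficients of $f$ are $O(p^2)$, so $|B(1)|\le|f(1)|\ll p^3$. By Lemma~\ref{lem:A},
\begin{equation}\label{eq:pmu}
p\mu=\sum_\beta-\log|1-w_\beta|+O(p^{2/3}\log p).
\end{equation}
As $f$ is reciprocal, $f(z)=0$. Write $z=e((a+t)/p)$ with $a\in\{0,\dots,p-1\}$, $\lvert\Re t\rvert\le1/2$ and $\Im t\ge0$. Then $w_\beta=e(t)$, and $t\ne0$ by Lemma~\ref{lem:cyc}.

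If $a=0$, then $\lvert\arg\beta\rvert\le\pi/p$. By the Erd\H{o}s--Tur\'an theorem \cite{ET}, applied to the polynomial $F/X$ with coefficients $\pm1$, there are $O(\sqrt{p\log p})$ such roots. For each of them $1\le|f(1)-f(z)|\ll p^4|1-z|\ll p^3|t|$, so $|1-w_\beta|\gg\min(1,|t|)\gg p^{-3}$. Their contribution to \eqref{eq:pmu} is thus absorbed by the error term. If $\lvert\Re t\rvert\ge1/4$, then $\Re w_\beta\le0$, so $-\log|1-w_\beta|\le0$.

It remains to consider $a\ne0$ and $\lvert\Re t\rvert<1/4$. Since $F(\zeta^b)=\chi(b)F(\zeta)$, partial fractions give
\[
G(z)=\frac{F(\zeta)}p\sum_{b\bmod p}\frac{\chi(b)}{1-z\zeta^{-b}}
=\frac{iF(\zeta)}{2p}\sum_{j\bmod p}\chi(a+j)\cot\frac{\pi(t-j)}p.
\]
Expanding the cotangents, we find that $t$ is a zero of
\[
\Psi_a(t)\coloneqq\sum_{j\in\Z}\frac{\chi(a+j)}{t-j},
\]
where sums over $\Z$ are taken symmetrically. By convexity,
\begin{equation}\label{eq:tail}
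\sum_{j\ne0}|t-j|^{-2}\le\sum_{j\ne0}(1/4-j)^{-2}=2\pi^2-16<3.74.
\end{equation}

\emph{Nonreal $t$.} Taking imaginary parts gives $\sum_j\chi(a+j)|t-j|^{-2}=0$, so $|t|^{-2}<3.74$ by \eqref{eq:tail}. Hence $(\Im t)^2>1/3.74-1/16>0.45^2$, so $|w_\beta|<e^{-0.9\pi}<0.06$ and $-\log|1-w_\beta|<1/16\le\lambda$.

\emph{Real $t$.} Here $z=\beta$. Put $S_a\coloneqq\sum_{j\ne0}\chi(a+j)/j$. The equation $\Psi_a(t)=0$ says that
\[
S_a=\frac{\chi(a)}t+\sum_{j\ne0}\chi(a+j)\Bigl(\frac1{t-j}+\frac1j\Bigr).
\]
The expressions in parentheses all have the sign of $-t$, and they add up to $\pi\cot\pi t-1/t$. Thus $\chi(a)S_a$ has the sign of $t$, and $|S_a|\ge\pi\lvert\cot\pi t\rvert$. By \eqref{eq:tail}, $\Psi_a$ is strictly monotone on each of $(-1/4,0)$ and $(0,1/4)$. Therefore each $a$ arises in this way from at most one root $\beta$.

Suppose that $-\log|1-w_\beta|>\lambda$. Since $|1-w_\beta|=2\lvert\sin\pi t\rvert$, we get $\cos^2\pi t>3/4$, and so $|1-w_\beta|^{-2}\le\frac13\cot^2\pi t\le S_a^2/(3\pi^2)$. The inequality $\log x\le x/e$ now gives
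\begin{equation}\label{eq:excess}
-\log|1-w_\beta|-\lambda\le\frac{S_a^2e^{-2\lambda}}{6e\pi^2}.
\end{equation}
Finally, $S_a=\frac\pi p\sum_{0<|j|<p/2}\chi(a+j)\cot(\pi j/p)$, and $\sum_{a\bmod p}\chi(a+j)\chi(a+j')$ equals $p-1$ if $j\equiv j'\pmod p$ and $-1$ otherwise. Hence
\[
\sum_{a\bmod p}S_a^2\le p\sum_{0<|j|<p/2}\Bigl(\frac\pi p\cot\frac{\pi j}p\Bigr)^2\le p\sum_{j\ne0}\frac1{j^2}=\frac{\pi^2p}3.
\]
Summing \eqref{eq:excess} over $a$ and inserting the result in \eqref{eq:pmu} proves the lemma.
\end{proof}

\begin{lemma}\label{lem:upper}
We have $\mu e^H\le0.075$. In particular, $1<M(B)<1.08$ and $H\ll\log\log p$.
\end{lemma}

\begin{proof}
If $H\le1/8$, then $\mu=Hd/p\le1/16+o(1)$, and $e^{1/8}/16<0.071$. If $H>1/8$, take $\lambda=H/2$ in Lemma~\ref{lem:arch}. Then $\lambda d=p\mu/2$, so $\mu\le e^{-H}/(9e)+O(p^{-1/3}\log p)$. The error term is $o(\mu)$ by \eqref{eq:AZ}, and $1/(9e)<0.041$. The remaining assertions follow from this bound and \eqref{eq:AZ}.
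\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:main}

We keep the notation of \S\ref{sec:arch}, so $f$ is assumed to be reducible. We will show that, for $r=2^ku$, the $r$th powers of the roots of $B$ form large $2$-adic clusters, which makes their discriminant large. That a large discriminant forces a large Mahler measure goes back to Mahler \cite{Mahler}; see \cite[\S9]{Smyth} and \cite{DK} for applications to Lehmer's problem. We first check that few of these powers coincide.

\begin{lemma}\label{lem:tau}
Let $\beta$ be a root of $B$, let $r\ge1$, and let $\tau\coloneqq[\Q(\beta):\Q(\beta^r)]$. Then $\tau\ll\mu(\log p)^{13}$.
\end{lemma}

\begin{proof}
Let $L\coloneqq\Q(e(1/r))$. The extension $L(\beta)/L(\beta^r)$ is Galois, and $\sigma\mapsto\sigma(\beta)/\beta$ embeds its group in the group of $r$th roots of unity. If the extension is nontrivial, there is a prime $q$ such that $\eta\beta$ is a root of $B$ whenever $\eta^q=1$; note that $q\le d<p$. By \eqref{eq:dist} and Lemma~\ref{lem:cyc}, $\beta^q$ is then a root of $f$. Its degree is at most $d/q<\deg A$, so it is a root of $Q$, contrary to the minimality of $d$. Hence $[L(\beta):L]=[L(\beta^r):L]\le d/\tau$, and \eqref{eq:AZ} gives the result.
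\end{proof}

We now view the roots of $B$ in $\overline{\Q}_2$, with the valuation $v$ normalized by $v(2)=1$. Modulo $2$, the polynomial $B$ divides $X^{p-1}-1\equiv(X^m-1)^{2^k}$. So for each root $\beta$ there is a unique $m$th root of unity $\xi_\beta$ with $v(\beta-\xi_\beta)>0$. Let $n_\beta\le2^k$ be the number of roots $\beta'$ with $\xi_{\beta'}=\xi_\beta$. Equivalently, $n_\beta$ is the multiplicity of the reduction of $\xi_\beta$ as a root of $B\bmod2$. Define
\[
\rho_\beta\coloneqq\min_{0\le i\le k}\Bigl(i+\frac{2^{k-i}}{n_\beta}\Bigr).
\]
The following lemma says that a small cluster must be tight, and that the tightness is limited by $H$. Part~(iii) is a variant of the resultant argument of Borwein, Dobrowolski and Mossinghoff \cite{BDM}.

\begin{lemma}\label{lem:cluster}
With this notation,
\begin{itemize}
\item[(i)] $v(\beta^r-\xi_\beta^r)\ge\rho_\beta$ for every positive multiple $r$ of $2^k$;
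\item[(ii)] $\rho_\beta\ge1$ and $n_\beta\rho_\beta\ge2^{k+1-\rho_\beta}$;
\item[(iii)] $\sum_\beta(\rho_\beta-1)\log2\le dH$.
\end{itemize}
\end{lemma}

\begin{proof}\hfill
\begin{itemize}
\item[(i)] Write $\beta=\xi_\beta(1+\delta)$. The degree of $\beta$ over the unramified field $\Q_2(\xi_\beta)$ is at most $n_\beta$, so $v(\delta)\ge1/n_\beta$. If $1\le a\le2^k$ and $v(a)=k-i$, then $\binom{2^k}a$ has valuation $i$ and $a\ge2^{k-i}$. Thus $v((1+\delta)^{2^k}-1)\ge\rho_\beta$, and the same bound holds with $r$ in place of $2^k$.
\item[(ii)] Let $i$ attain the minimum, and put $y\coloneqq2^{k-i}/n_\beta$. Then $y\ge1$: for $i=0$ this holds since $n_\beta\le2^k$, and for $i\ge1$ since $i+y\le i-1+2y$. Hence $\rho_\beta\ge i+1$, and $n_\beta\rho_\beta\ge n_\beta y=2^{k-i}\ge2^{k+1-\rho_\beta}$.
\item[(iii)] The integer $\prod_\beta(\beta^{p-1}-1)$ is nonzero by Lemma~\ref{lem:cyc}. Its valuation is at least $\sum_\beta\rho_\beta$ by (i), and its absolute value is at most $2^dM(B)^p=2^de^{dH}$.\qedhere
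\end{itemize}
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $r\coloneqq2^ku\ge(\log p)^{15}$, and let $\tau$ be as in Lemma~\ref{lem:tau}. The minimal polynomial of $\beta^r$ has degree $d/\tau$ and Mahler measure $e^{r\mu/\tau}$. Each of its roots is the $r$th power of exactly $\tau$ roots of $B$. Let $\Delta$ be the product of the $\beta^r-\beta'^r$ over all ordered pairs of roots of $B$ with $\beta^r\ne\beta'^r$. Up to sign, $\Delta$ is the discriminant of this minimal polynomial raised to the power $\tau^2$, so it is a nonzero integer. By \cite{Mahler}, a polynomial of degree $n$ and measure $M$ has discriminant at most $n^nM^{2n-2}$ in absolute value. Therefore
\begin{equation}\label{eq:Dupper}
v(\Delta)\log2\le\log|\Delta|\le\tau d\log p+2rd\mu.
\end{equation}

Call $\beta$ \emph{good} if the reduction $\xi$ of $\xi_\beta$ satisfies \eqref{eq:crit}, and let $d_1$ be the number of good roots. By hypothesis and \eqref{eq:AZ},
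\[
\frac{d-d_1}d\le\frac{2^km}{d(\log p)^{15}}\le\frac H{\mu(\log p)^{15}}\ll\frac H{(\log p)^2}.
\]
Since $H\ll\log\log p$, we have $d_1=(1-o(1))d$ and $Hd/d_1=H+o(1)$.

Let $\beta$ be good. The conjugates of $\xi$ over $\FF_2(\xi^u)$ are at least $u/4$ in number, they have the same $u$th power, and each is a root of $B\bmod2$ of multiplicity $n_\beta$. So at least $un_\beta/4$ roots $\beta'$ satisfy $\xi_{\beta'}^r=\xi_\beta^r$ and $\rho_{\beta'}=\rho_\beta$. For these, $v(\beta^r-\beta'^r)\ge\rho_\beta$ by Lemma~\ref{lem:cluster}(i), and at most $\tau$ of them have $\beta'^r=\beta^r$. All other factors of $\Delta$ have nonnegative valuation. Using Lemma~\ref{lem:cluster}(ii) and (iii), we obtain
\[
v(\Delta)\ge\sum_{\beta\text{ good}}\Bigl(\frac{un_\beta}4-\tau\Bigr)\rho_\beta
\ge\frac r4\sum_{\beta\text{ good}}2^{1-\rho_\beta}-O(\tau d\log p).
\]
Since $\rho_\beta\ge1$ for all $\beta$, Lemma~\ref{lem:cluster}(iii) and the inequality of arithmetic and geometric means show that the last sum is at least $d_1e^{-Hd/d_1}=(1-o(1))de^{-H}$. Comparing with \eqref{eq:Dupper} and dividing by $rd$ gives
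\[
(1-o(1))\frac{\log2}4\,e^{-H}\le2\mu+O\Bigl(\frac{\tau\log p}r\Bigr)=(2+o(1))\mu,
\]
where the last step uses Lemma~\ref{lem:tau}. Thus $\mu e^H\ge(\log2)/8-o(1)$. As $(\log2)/8>0.086$, this contradicts Lemma~\ref{lem:upper}.
\end{proof}

\section{Proof of Theorem~\ref{thm:short}}\label{sec:short}

Let $2^j$ be the least power of $2$ that is at least $(\log x)^{15}$. By the Siegel--Walfisz theorem, there are $\gg x/(\log x)^{16}$ primes $p\le x$ with $p\equiv1\pmod{2^j}$. Theorem~\ref{thm:main} applies to them with $u=1$, which proves the first assertion.

Now fix a reduced residue class $a\bmod q$ and an odd prime $\ell\nmid q$; implied constants may depend on these. Let $\ell^s$ be the exact power of $\ell$ dividing $2^{\ell-1}-1$. Let $u=\ell^j$ be the least power of $\ell$ that is at least $(\log x)^{15}$, with $x$ so large that $j\ge s$. By the Siegel--Walfisz theorem, there are $\gg x/(u^4\log x)$ primes $p\le x$ with $p\equiv a\pmod q$ and $p\equiv1\pmod{u^4}$. The number of these for which $p-1$ has a prime factor $\equiv1\pmod u$ is at most
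\[
\sum_{n\le x}\frac x{u^4(nu+1)}\ll\frac{x\log x}{u^5},
\]
which is negligible. Take one of the others, and write $p-1=2^km$ with $m$ odd.

Write $\ord_n(2)$ for the order of $2$ modulo $n$. Suppose that $n\mid m$ and that $\ell^i$ is the exact power of $\ell$ in $n$, with $i\ge2j$. The $\ell$-adic valuation of $\ord_{\ell^i}(2)$ is $i-s\ge j$. For every other prime power dividing $n$, the corresponding valuation is less than $j$, by the choice of $p$. So $\ord_n(2)$ has $\ell$-adic valuation $i-s$. All but at most $m/u$ of the $m$th roots of unity $\xi\in\overline{\FF}_2$ have order $n$ divisible by $u^3$. For these, $[\FF_2(\xi):\FF_2(\xi^u)]=\ord_n(2)/\ord_{n/u}(2)$ is therefore a multiple of $u$. Theorem~\ref{thm:main} shows that $f_p$ is irreducible, and $p>u^4$ tends to infinity with $x$. \qed

\section{Proof of Theorem~\ref{thm:cond}}\label{sec:cond}

Part (ii) is immediate from Lemma~\ref{lem:upper}. For part (i), assume GRH. Write $p-1=2^km$ with $m$ odd. It suffices to show that for almost all $p\le x$ there is a prime $\ell\mid m$ such that
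\begin{equation}\label{eq:ell}
\ell\ge(\log x)^{15},\qquad \frac{\ell-1}2\ \Big|\ \ord_\ell(2),\qquad \gcd\Bigl(\frac{\ell-1}2,\varphi(m/\ell)\Bigr)=1.
\end{equation}
Indeed, all but $m/\ell$ of the $m$th roots of unity $\xi$ have order divisible by $\ell$. For these, $(\ell-1)/2$ divides $[\FF_2(\xi):\FF_2]$, while $[\FF_2(\xi^\ell):\FF_2]$ divides $\varphi(m/\ell)$. So \eqref{eq:crit} holds with $u=\ell$.

Set
\[
L\coloneqq\log\log x,\qquad y\coloneqq L^4,\qquad z_1\coloneqq\exp((\log x)^{1/3}),\qquad z_2\coloneqq\exp((\log x)^{2/3}).
\]
Let $\mathcal L$ be the set of primes $\ell\in(z_1,z_2]$ such that $(\ell-1)/2$ has no prime factor $\le y$ and divides $\ord_\ell(2)$. We use two consequences of GRH. The first is the estimate
\begin{equation}\label{eq:AP}
\pi(z;q,a)=\li(z)/\varphi(q)+O(\sqrt z\log z)\qquad(q\le z,\ \gcd(a,q)=1).
\end{equation}
The second is due to Hooley \cite{Hooley} and concerns the index $(\ell-1)/\ord_\ell(2)$. For an odd prime $q\le\log z$, there are $\li(z)/(q(q-1))+O(\sqrt z\log z)$ primes $\ell\le z$ whose index is divisible by $q$. Moreover, there are $O(z\log\log z/(\log z)^2)$ primes $\ell\le z$ whose index has a prime factor $>\frac16\log z$.

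The condition that $(\ell-1)/2$ has no prime factor $\le y$ selects a proportion $\asymp1/\log y$ of the reduced classes to a modulus $e^{O(y)}=z_1^{o(1)}$. By \eqref{eq:AP}, for $z\in[z_1,z_2]$ it holds for $\gg z/(\log z\log y)$ primes $\ell\in(z,2z]$. If such a prime has $(\ell-1)/2\nmid\ord_\ell(2)$, then its index has a prime factor $>y$. By Hooley's estimates, this happens for only $O(z/(y\log z))$ of them. Consequently
\[
\Lambda\coloneqq\sum_{\ell\in\mathcal L}\frac1{\ell-1}\gg\frac L{\log y}\longrightarrow\infty.
\]
Let $W(p)$ be the number of $\ell\in\mathcal L$ dividing $p-1$. Expanding the square and applying \eqref{eq:AP} to moduli at most $z_2^2=x^{o(1)}$ gives $\sum_{p\le x}(W(p)-\Lambda)^2\ll\Lambda\pi(x)$. So $W(p)\ge1$ for almost all $p\le x$.

Next we discard those $p\le x$ for which there is a prime $q\in(y,z_2]$ such that either
\begin{itemize}
\item[(a)] $q^2\mid p-1$, or
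\item[(b)] $p-1$ has distinct prime factors $\ell\le z_2$ and $\ell'$, both congruent to $1$ modulo $q$.
\end{itemize}
By the Brun--Titchmarsh inequality, (a) holds for $O(\pi(x)/y)$ primes. The same inequality shows that the sum of the reciprocals of the primes $\equiv1\pmod q$ up to $x$ is $O(L/q)$. To count (b), fix $q$ and $\ell$. The primes $\ell'\le\sqrt x$ account for $\ll\sum_{\ell'}\pi(x)/(\ell\ell')\ll\pi(x)L/(q\ell)$ values of $p$. If $\ell'>\sqrt x$, write $p-1=s\ell\ell'$ and $\ell'=qn+1$. Then $s\ell\le\sqrt x$ and $n\le x/(qs\ell)$, and both $qn+1$ and $qs\ell n+s\ell+1$ are prime. These two linear forms have determinant $q$, and $x/(qs\ell)\ge x^{1/3}$. By the upper bound sieve \cite[Theorem~2.3]{HR}, the number of such $n$ is
\[
\ll\Bigl(\frac{qs\ell}{\varphi(qs\ell)}\Bigr)^2\frac x{qs\ell(\log x)^2}\ll\frac{L^2x}{qs\ell(\log x)^2}.
\]
Summing over $s$ gives $O(\pi(x)L^2/(q\ell))$. Summing over $\ell$ and $q$, we see that (b) holds for $\ll\pi(x)L^3\sum_{q>y}q^{-2}\ll\pi(x)/L$ primes.

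Let $p$ be a remaining prime with $W(p)\ge1$, and let $\ell\in\mathcal L$ divide $p-1$. The first two conditions in \eqref{eq:ell} hold by the definition of $\mathcal L$. Since (a) fails, $\ell\nmid m/\ell$. A prime $q$ dividing $(\ell-1)/2$ lies in $(y,z_2]$, so if it also divided $\varphi(m/\ell)$, then (a) or (b) would hold. This verifies the third condition in \eqref{eq:ell}. \qed

\end{document}
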